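\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dist}{dist}

\title{Reconstruction from nonuniform Fourier samples above the Landau rate: Density suffices up to arbitrarily small perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Keywords:} Nonuniform sampling, Landau density, Fourier frames, Jittered sampling, Stable sampling rates.

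\begin{abstract}
Landau showed that a function supported on a compact set $D\subseteq\R^d$ can be stably recovered from Fourier samples only if their density is at least the measure of $D$. For an interval, any larger density is sufficient. In several variables no density is sufficient, and the known sampling sets near Landau's rate are specially constructed.

We prove that density is sufficient up to an arbitrarily small perturbation, in every dimension, for every compact $D$ and for every sampling geometry. If a relatively separated set has lower density larger than the measure of $D$, then its points can be moved by at most $\eps$ so as to give a Fourier frame with lower bound $\eps^C$. A dual statement holds for Riesz sequences. Consequently, the one-dimensional density theorems of Beurling and Kahane hold for a generic bounded perturbation of any such set, for all compact, respectively bounded open, spectra at once.

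If the points are perturbed independently at random, the sampling problem at bandwidth $K$ has condition number at most $\exp(C(\log K)^{1/(d+1)})$, and the exponent is sharp. As an application, stable sampling rates are independent of the sampling geometry at all densities above Landau's.
\end{abstract}

\section{Introduction}

\subsection{Nonuniform Fourier sampling and density}
Let $D\subseteq\R^d$ be compact. We want to recover $f\in L^2(D)$ from the values of $\hat f(\xi)=\int f(x)e^{-2\pi i\xi\cdot x}\,dx$ on a countable family of points $\Omega=(\omega_j)_{j\in I}$. Throughout, $\Omega$ is \emph{relatively separated}: the number of its points in a unit cube is bounded. Repetitions are allowed. Recovery is stable when $\Omega$ gives a \emph{Fourier frame} for $L^2(D)$, that is, when for some $A,B>0$
\begin{equation}\label{frame}
A\|f\|^2\le\sum_{j}|\hat f(\omega_j)|^2\le B\|f\|^2,\qquad f\in L^2(D).
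\end{equation}
The dual property is that $\Omega$ gives a \emph{Riesz sequence} in $L^2(D)$, meaning that $\|\sum_jc_je^{2\pi i\omega_j\cdot x}\|_{L^2(D)}\asymp\|c\|_2$.

Let $\cD^-(\Omega)$ and $\cD^+(\Omega)$ be the lower and upper Beurling densities. Landau \cite{La} proved that frames satisfy $\cD^-(\Omega)\ge\meas(D)$ and that Riesz sequences satisfy $\cD^+(\Omega)\le\meas(D)$. When $D$ is an interval and $\Omega$ is separated, the strict inequalities are sufficient, by theorems of Beurling and Kahane \cite{Be,Ka}. This fails already for two intervals. For $d\ge2$ it fails at every density, since $\hat f$ can vanish on a family of equidistant hyperplanes. Three kinds of substitutes are available.

\begin{itemize}
\item[(i)] \emph{Gap conditions.} If $D$ is a symmetric convex body with polar $D^\circ$, and $\Omega+\delta D^\circ=\R^d$ for some $\delta<1/4$, then \eqref{frame} holds \cite{Be,OU2}; see \cite{AGH} for weighted frames. Under this condition, Adcock, Gataric and Romero \cite{AGR} estimated the lower frame bound. They also showed that the bandwidth needed for stable reconstruction in a given finite-dimensional space does not depend on the geometry of $\Omega$. The condition is expensive, however. It forces the density to exceed Landau's by a factor of at least $4^d/(\meas(D)\meas(D^\circ))$, which is $d!$ for a cube and $36/\pi^2$ for a ball in $\R^3$.

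\item[(ii)] \emph{Special geometries.} Densities arbitrarily close to Landau's are reached by suitable unions of lattice cosets \cite{Ma}, by the small perturbations of a lattice constructed by Olevskii and Ulanovskii \cite{OU1,OU2}, and by the simple quasicrystals of Matei and Meyer \cite{MM}. The last two are \emph{universal}: one set serves all compact spectra of measure smaller than its density. For recent existence results near the critical density see \cite{BV}, and for the nonexistence of Riesz bases see \cite{OC,Wa}. In these constructions the geometry of the sampling set cannot be prescribed.

\item[(iii)] \emph{Random points.} Bass and Gr\"ochenig \cite{BG1,BG2,BG3} proved sampling inequalities with high probability for trigonometric polynomials and for functions concentrated on a cube. The number of samples exceeds the dimension by a logarithmic factor. They also showed that natural random sets almost surely violate \eqref{frame}. For an interval, see \cite{SU,CL}.
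\end{itemize}

This leaves open what role geometry plays at densities above Landau's. We show that every geometric obstruction there is removed by moving the points by an arbitrarily small amount.

\subsection{Our contribution}
For a bounded family $\tau=(\tau_j)_{j\in I}$ of vectors in $\R^d$ we write
\[
X_j=\omega_j+\tau_j,\qquad\Omega_\tau=(X_j)_{j\in I},\qquad\|\tau\|_\infty=\sup_j|\tau_j|_\infty .
\]
We call $\Omega_\tau$ an \emph{$\eps$-perturbation} of $\Omega$ if $\|\tau\|_\infty\le\eps$. It has the same densities as $\Omega$. The results below are proved in Section \ref{sec_final}.

\subsubsection*{A converse to Landau's theorem}

\begin{theorem}\label{th_samp}
Let $D\subseteq\R^d$ be compact and let $\cD^-(\Omega)>\meas(D)$. There is a constant $C=C(D,\Omega)$ such that, for every $0<\eps\le1/2$, some $\eps$-perturbation of $\Omega$ satisfies
\begin{equation}\label{eq_main}
\eps^{C}\|f\|^2\le\sum_j|\hat f(X_j)|^2\le C\|f\|^2,\qquad f\in L^2(D).
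\end{equation}
Moreover, for all measurable $Y\subseteq\R^d$ and all $M>0$,
\begin{equation}\label{eq_local}
\eps^{C}\int_Y|\hat f|^2\le\sum_{X_j\in Y+B_M}|\hat f(X_j)|^2+Ce^{-\sqrt M}\|f\|^2,\qquad f\in L^2(D).
\end{equation}
\end{theorem}

\begin{theorem}\label{th_int}
Let $D\subseteq\R^d$ be bounded and open and let $\cD^+(\Omega)<\meas(D)$. For every $\eps>0$, some $\eps$-perturbation of $\Omega$ gives a Riesz sequence in $L^2(D)$.
\end{theorem}

No convexity, connectedness or boundary regularity of $D$ is required. The density hypothesis of Theorem \ref{th_samp} cannot be weakened. Smaller densities are excluded by Landau's theorem. Equality is not enough either: by Kadec's theorem, small perturbations of $\Z\setminus\{0\}$ give incomplete systems in $L^2([0,1])$. The loss of a power of $\eps$ in \eqref{eq_main} is also unavoidable (Proposition \ref{prop_sharp}).

It follows that universal sets are found next to every configuration, and are in fact typical.

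\begin{corollary}\label{coro_generic}
For every $\Omega$ there is a dense $G_\delta$ set of $\tau\in\ell^\infty(I;\R^d)$ such that $\Omega_\tau$ gives
\begin{itemize}
\item[(a)] a Fourier frame for $L^2(D)$, for every compact $D$ with $\meas(D)<\cD^-(\Omega)$;
\item[(b)] a Riesz sequence in $L^2(D)$, for every bounded open $D$ with $\meas(D)>\cD^+(\Omega)$.
\end{itemize}
\end{corollary}

The closest earlier results are those of Olevskii and Ulanovskii \cite{OU1,OU2}, which provide small perturbations with these properties when $\Omega$ is a lattice. To our knowledge, the general case is new even for $d=1$.

\subsubsection*{Random perturbations}
A \emph{random jitter of spread $\eps$}, where $0<\eps\le1/2$, is a family of independent random vectors $\tau_j\in[-1,1]^d$ whose densities are bounded by $\eps^{-d}$. The basic example is the \emph{uniform jitter}, where each $\tau_j$ is uniformly distributed in $[-\eps/2,\eps/2]^d$. In an infinite set, random jitter may produce arbitrarily bad patches. At finite bandwidth, their effect is smaller than any power of the bandwidth.

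\begin{theorem}\label{th_rand}
Let $D\subseteq\R^d$ be compact and let $\cD^-(\Omega)>\meas(D)$. There is $C=C(D,\Omega)$ with the following property. Let $\tau$ be a random jitter of spread $\eps$, let $K\ge2$ and $0<p<1$, and set
\[
A_K=\eps^C\exp\big(-C(\log(K/p))^{1/(d+1)}\big).
\]
With probability at least $1-p$, for all $f\in L^2(D)$, all measurable $Y\subseteq B_K$ and all $0<M\le K$,
\begin{equation}\label{eq_rand}
A_K\int_Y|\hat f|^2\le\sum_{X_j\in Y+B_M}|\hat f(X_j)|^2+Ce^{-\sqrt M}\|f\|^2.
\end{equation}
\end{theorem}

The exponent $1/(d+1)$ is optimal in every dimension (Proposition \ref{prop_sharp}). The constants given by our proofs are large, and we have not tried to make them numerically useful.

\subsubsection*{Universality of stable sampling rates}
For a subspace $\cR\subseteq L^2(D)$ let
\[
V(\cR,K)=\inf_{f\in\cR,\,\|f\|=1}\int_{B_K}|\hat f|^2,\qquad
V(\cR,\Omega,K)=\inf_{f\in\cR,\,\|f\|=1}\sum_{\omega_j\in B_K}|\hat f(\omega_j)|^2 .
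\]
These are the concentration measures of \cite{AGR}, here without weights. The second one governs the stability and accuracy of least-squares reconstruction in $\cR$ from the samples in $B_K$. In \cite{AGR} the two are compared under the gap condition. After a perturbation, density is enough.

\begin{corollary}\label{coro_rate}
Let $D$ be compact and $\cD^-(\Omega)>\meas(D)$. Let $\cR_N\subseteq L^2(D)$ be subspaces and let $K_N\to\infty$.
\begin{itemize}
\item[(a)] Let $\Omega_\tau$ be as in Theorem \ref{th_samp}. Then $\inf_NV(\cR_N,\Omega_\tau,K_N+M)>0$ for some $M$ if and only if $\inf_NV(\cR_N,K_N+M)>0$ for some $M$.
\item[(b)] Let $\tau$ be a random jitter and suppose that $\inf_NV(\cR_N,K_N)>0$. Almost surely, for all large $N$,
\[
V\big(\cR_N,\Omega_\tau,K_N+\sqrt{K_N}\big)\ge\exp\big(-C(\log K_N)^{1/(d+1)}\big).
\]
\end{itemize}
\end{corollary}

\subsection{Technical overview}
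On a cube of side $L$, the functions $\hat f$ have about $\meas(D)L^d$ degrees of freedom, up to an error $e^{-cL}$. A larger number of generic points determines that many parameters. This remark alone proves nothing, because the smallest singular value of the system has to exceed the error.

We reveal the perturbed points one at a time and follow a regularized Gram determinant. Each new point multiplies it by a factor given by the value of a positive bandlimited function, which depends only on the earlier points. Expanding a determinant row by row in this way is standard for random matrices, see e.g.\ \cite{TV}. Here we choose the order adaptively, so that the function has bounded doubling index near the next point. This is possible by a version of a lemma of Donnelly and Fefferman \cite{DF}. Now suppose that $\hat f$ is very small at the samples, but not on most of the cube. Then almost every sample contributes almost a full degree of freedom to the determinant, which contradicts the dimension count. The convergence of the logarithmic integral of $\hat f$ supplies a cube to which this argument applies.

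The Lov\'asz local lemma gives one perturbation that works in all cubes. The passage to $L^2$ estimates uses a device of Olevskii and Ulanovskii \cite{OU2}, in the localized form of \cite{AGR}. For Riesz sequences, we bound the Gram determinant by deforming a periodic configuration into the given one.

\subsection{Organization}
Section \ref{sec_not} fixes notation. Section \ref{sec_app} gives applications and the examples that show sharpness. Section \ref{sec_back} collects auxiliary facts on bandlimited functions. The estimates on a single cube are proved in Section \ref{sec_main}, and Section \ref{sec_final} derives the results stated above.

\section{Notation}\label{sec_not}
We write $\|\cdot\|$ for the $L^2$ norm, $B_K$ for the closed Euclidean ball of radius $K$ about the origin, and $\sinc s=\sin(\pi s)/(\pi s)$. For $\eta>0$ we set $D_\eta=D+[-\eta,\eta]^d$. If $D$ is compact, then $\meas(D_\eta)\to\meas(D)$ as $\eta\to0$. The positive constants $c,C$ may change from line to line. They may depend on $D$, $\Omega$ and fixed auxiliary parameters, but not on $\eps$, $\tau$, $L$, $K$, $M$, $p$ or the position of a cube.

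\paragraph{Cubes and densities.} Let $Q(\xi,L)=\xi+[-L/2,L/2)^d$. Then
\[
\cD^-(\Omega)=\liminf_{L\to\infty}\ \inf_\xi L^{-d}\,\#\{j:\omega_j\in Q(\xi,L)\},
\]
and $\cD^+(\Omega)$ is defined with $\limsup$ and $\sup$. We let $n_\Omega$ be the largest number of points of $\Omega$ in a closed unit cube, and put
\[
U_j=\omega_j+[-1,1]^d,\qquad J(Q)=\{j:U_j\subseteq Q\}.
\]
If $E\subseteq\R^d$ is measurable, then
\begin{equation}\label{count}
\#\{j:U_j\subseteq E\}\le n_\Omega\meas(E).
\end{equation}

\paragraph{Bandlimited functions.} Let $\cB_\sigma$ be the set of entire functions $F$ on $\C^d$ such that $|F(\xi+iy)|\le e^{\sigma(|y_1|+\dots+|y_d|)}$. Suppose that $D\subseteq[-\frac{\sigma}{2\pi},\frac{\sigma}{2\pi}]^d$. If $f\in L^2(D)$ and $|\hat f|\le1$ on $\R^d$, then $\hat f\in\cB_\sigma$. If $\meas(D)>0$, we write
\[
u_z(x)=\meas(D)^{-1/2}e^{2\pi iz\cdot x}\chi_D(x),\qquad z\in\C^d .
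\]
For real $\xi$ we have $\|u_\xi\|=1$ and $\hat f(\xi)=\meas(D)^{1/2}\langle f,u_\xi\rangle$. If $T$ is a contraction on $L^2(D)$, then $\xi\mapsto\langle Tu_\xi,u_\xi\rangle$ extends to the function $\langle Tu_z,u_{\bar z}\rangle\in\cB_{2\sigma}$.

\paragraph{Windows.} Given $\eta>0$, we fix a function $h$ that is the Fourier transform of a smooth probability density on $[-\eta,\eta]^d$ and satisfies $|h(\xi)|\le Ce^{-\sqrt{|\xi|}}$; see \cite[Theorem 1.3.5]{Ho}. Thus $|h|\le h(0)=1$. For large $L$ we put
\[
H_L(\xi)=h(\xi)\prod_{k=1}^d\sinc^{2n}(\eta\xi_k/n),\qquad n=\lfloor\eta L/4\rfloor .
\]
This is the Fourier transform of a probability density on $[-2\eta,2\eta]^d$. As $L\to\infty$, $H_L\to h$ pointwise. Since $|\sinc s|\le1/\pi$ for $|s|\ge1$,
\begin{equation}\label{window}
|H_L|\le|h|,\qquad|H_L(\xi)|\le Ce^{-\eta L/2}|h(\xi)|\quad\text{if }|\xi|_\infty\ge L/4 .
\end{equation}

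\section{Applications and examples}\label{sec_app}

\subsection{Nonuniform Fourier matrices}

\begin{proposition}\label{prop_matrix}
Let $D$ be compact with nonempty interior, let $\cD^-(\Omega)>\meas(D)$, and let $\tau$ be a random jitter. Consider the matrix
\[
\big(e^{-2\pi ik\cdot X_j/N}\big)_{j,k},\qquad|X_j|_\infty\le N/2+\sqrt N,\quad k\in\Z^d\cap ND .
\]
Almost surely, for all large $N$, it has full column rank and condition number at most $\exp(C(\log N)^{1/(d+1)})$.
\end{proposition}

\begin{proof}
Fix $\eta$ with $\meas(D_\eta)<\cD^-(\Omega)$. Given coefficients $c_k$, let $f(x)=N^{d/2}\sum_kc_k\chi_{Q(0,1)}(Nx-k)$. For large $N$ we have $f\in L^2(D_\eta)$, and $\|f\|=\|c\|_2$. Moreover,
\[
\hat f(\xi)=P(\xi)\prod_{l=1}^d\sinc(\xi_l/N),\qquad P(\xi)=N^{-d/2}\sum_kc_ke^{-2\pi ik\cdot\xi/N}.
\]
Hence $|\hat f|\asymp|P|$ for $|\xi|_\infty\le3N/4$, and $\int_{Q(0,N)}|P|^2=\|c\|_2^2$. Lemma \ref{lem_bessel} bounds $\sum_j|P(X_j)|^2$ from above by $C\|c\|_2^2$. For the lower bound, apply Theorem \ref{th_rand} to $D_\eta$ with $Y=Q(0,N)$, $K=dN$, $M=\sqrt N$ and $p=N^{-2}$. The last term in \eqref{eq_rand} is $o(A_K)\|c\|_2^2$. The Borel--Cantelli lemma finishes the proof.
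\end{proof}

If $\meas(\partial D)=0$ and $\cD^\pm(\Omega)=(1+\gamma)\meas(D)$, the ratio of rows to columns tends to $1+\gamma$. Here $\gamma>0$ is arbitrary.

\subsection{Polynomial and wavelet coefficients}
Let $D=[-1/2,1/2]^d$ and $\cD^-(\Omega)>1$. Let $\cR_N$ consist of the polynomials on $D$ of degree at most $N$ in each variable. For $d=1$ and any $\theta>0$, one has $V(\cR_N,cN^2)\ge1-\theta$ if $c$ is large \cite[Section 3.1]{AGR}. Applying this in each variable gives the same statement in all dimensions. By Corollary \ref{coro_rate}, an arbitrarily small perturbation of $\Omega$ allows uniformly stable recovery in $\cR_N$ from the samples in $B_{CN^2}$.

Similarly, for $d=2$, the boundary-corrected Daubechies wavelet spaces of scale $J$ satisfy $V(\cR_J,c2^J)\ge1/2$ for large $c$ \cite[Section 3.2]{AGR}. Hence the samples in $B_{C2^J}$ suffice. In \cite{AGR} such rates were obtained under the gap condition, which requires density at least $d!$.

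\subsection{Sharpness of the bounds}

\begin{proposition}\label{prop_sharp}
Let $k\ge1$. Suppose that $\Omega$ lies in $\Z\times\R^{d-1}$ and that the interior of $D$ contains the points $(l,0,\dots,0)$, $l=0,\dots,k$.
\begin{itemize}
\item[(a)] For $\eps\le1/2$, the lower frame bound of every $\eps$-perturbation of $\Omega$ is at most $C\eps^{2k}$.
\item[(b)] Let $\tau$ be a uniform jitter. With probability tending to $1$ as $K\to\infty$, there is $f\in L^2(D)$ with $\|f\|=1$, $\int_{B_K}|\hat f|^2\ge1/2$ and
$\sum_j|\hat f(X_j)|^2\le\exp(-c(\log K)^{1/(d+1)})$.
\end{itemize}
\end{proposition}

These hypotheses are compatible with $\cD^-(\Omega)>\meas(D)$. For $d\ge2$, take a cube $D$ and $\Omega=\Z\times a\Z^{d-1}$ with $a$ small. For $d=1$, take $\Omega=\Z$ and a union of short intervals.

\begin{proof}
The function $P(\xi)=(1-e^{-2\pi i\xi_1})^k$ satisfies $|P(X_j)|\le C|\tau_j|_\infty^k$. Fix $\eta$ so small that the cubes $(l,0,\dots,0)+[-2\eta,2\eta]^d$ lie in $D$. Part (a) follows by taking $\hat f=Ph$.

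For (b), let $L=c_1(\log K)^{1/(d+1)}$. For large $K$ there are at least $K^{3/4}$ disjoint cubes $Q(\nu,L)$ with $\nu\in\Z^d\cap B_{K/2}$. For each such cube $Q$, consider the event that $|\tau_j|_\infty\le e^{-L}$ for all $j\in J(Q)$. Its probability is at least $e^{-CL^{d+1}}$, which exceeds $K^{-1/2}$ if $c_1$ is small. These events are independent, so with probability tending to $1$ one of them occurs, say for $Q=Q(\nu,L)$.

Let $\hat f=P\,H_L(\cdot-\nu)$. As $K\to\infty$, $\|f\|\to\|Ph\|>0$ and the mass of $\hat f$ outside $B_K$ tends to $0$. Using the bound on $P$ for $j\in J(Q)$, and \eqref{window} for the other $j$, we get $\sum_j|\hat f(X_j)|^2\le Ce^{-cL}$. It remains to normalize $f$.
\end{proof}

\section{Sampling background}\label{sec_back}
The facts in this section are variants of classical results. We prove them in the form we need.

\subsection{Bessel bounds and local dimension}

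\begin{lemma}\label{lem_bessel}
Let $D$ be bounded. For $f\in L^2(D)$, measurable $Y$, $M\ge1$ and $\|\tau\|_\infty\le1$,
\begin{align}
\sum_{X_j\in Y}|\hat f(X_j)|^2&\le C\int_{Y+B_M}|\hat f|^2+\frac CM\|f\|^2,\label{bessel}\\
\sum_j|\hat f(X_j)-\hat f(\omega_j)|^2&\le C\|\tau\|_\infty^2\|f\|^2.\label{stab}
\end{align}
\end{lemma}

\begin{proof}
Take $\varphi\in C_c^\infty$ equal to $1$ on $D$. Then $\hat f=\hat f*\hat\varphi$, and so
\[
|\hat f(X_j)|^2\le\|\hat\varphi\|_1\int|\hat f(\xi)|^2|\hat\varphi(X_j-\xi)|\,d\xi .
\]
The sum of $|\hat\varphi(X_j-\xi)|$ over $X_j\in Y$ is at most $C$, and at most $C/M$ if $\xi\notin Y+B_M$. This gives \eqref{bessel}. For \eqref{stab}, argue in the same way with the bound $|\hat\varphi(X_j-\xi)-\hat\varphi(\omega_j-\xi)|\le C\|\tau\|_\infty(1+|\omega_j-\xi|)^{-d-1}$.
\end{proof}

\begin{lemma}\label{lem_dim}
Let $D$ be compact and $0<\meas(D)<\rho$. There is $c_0>0$ such that, for large $L$ and every cube $Q$ of side $L$, some subspace $E\subseteq L^2(D)$ satisfies $\dim E\le\rho L^d$ and $\dist(u_\xi,E)\le Ce^{-c_0L}$ for all $\xi\in Q$.
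\end{lemma}

\begin{proof}
After a modulation we may assume that $Q=Q(0,L)$. Choose $\eta$ with $(1+\eta)^d\meas(D_{2\eta})\le\rho$, and let $T=(1+\eta)L$ and $n=\lfloor\eta^2L/2\rfloor$. Let $\phi$ be the probability density on $\R$ proportional to $\sinc^{2n}(\eta s/n)$. For large $L$ the latter function has integral at least $1$, so $\int_{|s|\ge\eta L/2}\phi\le C\pi^{-2n}$. Put
\[
W(\xi)=\prod_{k=1}^d(\phi*\chi_{[-T/2,T/2]})(\xi_k).
\]
Then $W\ge0$ and $\sum_{l\in\Z^d}W(\cdot+Tl)=1$. Also $W\ge1-Ce^{-c_0L}$ on $Q$, and $\hat W$ is supported in $[-\eta,\eta]^d$. By Poisson summation,
\[
\sum_{l\in\Z^d}W(\xi+Tl)e^{2\pi ix\cdot(\xi+Tl)}=T^{-d}\sum_{\nu\in T^{-1}\Z^d}\hat W(\nu-x)e^{2\pi i\nu\cdot\xi}.
\]
For $\xi\in Q$ the left side differs from $e^{2\pi ix\cdot\xi}$ by at most $2(1-W(\xi))$. As a function of $x\in D$, the right side lies in the span $E$ of the functions $\hat W(\nu-\cdot)\chi_D$ with $\nu\in D_\eta\cap T^{-1}\Z^d$. For large $L$ their number is at most $T^d\meas(D_{2\eta})\le\rho L^d$.
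\end{proof}

\subsection{Small values of bandlimited functions}
The first lemma expresses the convergence of the logarithmic integral, and the second is a Cartan-type estimate; cf.\ \cite{Le}.

\begin{lemma}\label{lem_log}
Given $\sigma,\theta>0$, there is $i_0$ with the following property. Let $F\in\cB_\sigma$ satisfy $|F(\xi^*)|=1$ for some $\xi^*\in Q(\nu,1)$, and let $L\ge1$. Then for some $\ell\in\{L,2L,\dots,2^{i_0}L\}$,
\[
\meas\{\xi\in Q(\nu,\ell):|F(\xi)|<e^{-\theta\ell}\}\le\theta\ell^d .
\]
\end{lemma}

\begin{proof}
For a unit vector $v$, let $g(\zeta)=F(\xi^*+\zeta v)$. Then $|g(\zeta)|\le e^{\sigma\sqrt d\,|\mathrm{Im}\,\zeta|}$. By Cauchy's estimate, $|g(iy_0)|\ge1/2$ for some $y_0=y_0(\sigma,d)\in(0,1)$. The Poisson inequality
\[
\log|g(iy_0)|\le\sigma\sqrt d\,y_0+\frac1\pi\int_\R\frac{y_0\log|g(s)|}{s^2+y_0^2}\,ds
\]
gives $\int_\R(1+s^2)^{-1}\log(1/|g(s)|)\,ds\le C$. Integrating over $v$, we obtain
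\[
\int_{\R^d}(1+|\xi-\xi^*|)^{-d-1}\log(1/|F(\xi)|)\,d\xi\le C .
\]
With $\ell_i=2^iL$ we have $\sum_{i\ge0}\ell_i^{-d-1}\chi_{Q(\nu,\ell_i)}(\xi)\le C(1+|\xi-\xi^*|)^{-d-1}$. Hence, for some $i\le i_0$,
\[
\int_{Q(\nu,\ell_i)}\log(1/|F|)\le C\ell_i^{d+1}/i_0 .
\]
Take $i_0\ge C/\theta^2$ and use Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{lem_cartan}
Let $G$ be entire on $\C^d$, and let $\xi_0\in\R^d$, $r>0$ and $N\ge1$. Suppose that $G(\xi_0)\ne0$ and $|G(\xi_0+z)|\le e^N|G(\xi_0)|$ for all $z\in\C^d$ with $|z|_\infty\le4r$. Then, for $s>0$,
\[
\meas\{\xi\in\R^d:|\xi-\xi_0|_\infty\le r,\ |G(\xi)|\le s|G(\xi_0)|\}\le C_d\,r^dNs^{1/(2N)} .
\]
\end{lemma}

\begin{proof}
Put $a=es^{1/(2N)}$. We may assume that $a<1$. For $v\in\R^d$ with $|v|_\infty=r$, let $g(\zeta)=G(\xi_0+\zeta v)/G(\xi_0)$. By Jensen's formula, $g$ has at most $2N$ zeros $\zeta_k$ in the disc $|\zeta|<2$. Let $b$ be their Blaschke product for this disc. The harmonic function $N-\log|g/b|$ is nonnegative in the disc and at most $N$ at the origin. By Harnack's inequality, for $|\zeta|\le1$,
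\[
|g(\zeta)|\ge e^{-2N}|b(\zeta)|\ge e^{-2N}\prod_k\frac{|\zeta-\zeta_k|}3 .
\]
This exceeds $s$ unless $\zeta$ is within $3a$ of some $\zeta_k$. So the set of $\zeta\in[0,1]$ with $|g(\zeta)|\le s$ has length at most $12Na$. Now integrate over $v$.
\end{proof}

The next lemma says that the hypothesis of Lemma \ref{lem_cartan} holds with bounded $N$ at most points, even if the function is exponentially small there. Statements of this type go back to Donnelly and Fefferman \cite{DF}.

\begin{lemma}\label{lem_DF}
Let $L\ge16$ and let $G\in\cB_\sigma$ satisfy $|G|\ge e^{-L}$ on $\R^d$. Put
\[
N_G(\xi)=\max_{z\in\C^d,\ |z|_\infty\le8}\log\frac{|G(\xi+z)|}{|G(\xi)|}.
\]
Then $\int_QN_G^{1/2}\le C_{\sigma,d}L^d$ for every cube $Q$ of side $L$.
\end{lemma}

\begin{proof}
Let $w_0=\log|G|$, and let $w_k(z)$ be the maximum of $w_{k-1}$ over the points obtained by adding $\zeta\in\C$, $|\zeta|\le8$, to the $k$th coordinate of $z$. These functions are plurisubharmonic, and on $\R^d$ we have $N_G=\sum_{k=1}^d(w_k-w_{k-1})$, with nonnegative terms. Fix $k$. Fix real values of the other coordinates and regard $w=w_{k-1}$ as a function of the $k$th one. Then $w$ is subharmonic on $\C$ and $w(s+iy)\le C+\sigma|y|$. On $\R$ it is continuous, with $|w|\le CL$. It suffices to show that, for an interval $\Delta$ of length $L$,
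\begin{equation}\label{oneD}
\int_\Delta\Big(\max_{|\zeta|\le8}w(s+\zeta)-w(s)\Big)^{1/2}ds\le CL .
\end{equation}

\textbf{Step 1.} \emph{A monotone majorant.} Let $H(s+iy)=(P_{|y|}*w)(s)+\sigma|y|$, where $P_y$ is the Poisson kernel, and let $H=w$ on $\R$. By the Phragm\'en--Lindel\"of principle, $w\le H$. The function $H$ is continuous and is harmonic off $\R$. At real points it inherits the sub-mean inequality from $w$. So $H$ is subharmonic on $\C$.

For $b>0$, the function $H(s+i(2b-y))-H(s+iy)$ is subharmonic and bounded above in the half-plane $y>b$, and it vanishes on the boundary. It is therefore nonpositive there. Since $b$ is arbitrary, $\partial_yH\ge0$ for $y>0$.

\textbf{Step 2.} \emph{The gradient.} In the upper half-plane, $\Phi=\partial_yH+i\partial_sH$ is holomorphic with nonnegative real part. Hence $v=\sqrt2\,\mathrm{Re}\,\Phi^{1/2}$ is harmonic and $v\ge|\Phi|^{1/2}$. By Step 1, and by Harnack's inequality for $v$,
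\begin{align*}
\max_{|\zeta|\le8}w(s+\zeta)-w(s)&\le\max_{-8\le s'\le8}H(s+s'+8i)-H(s)\\
&\le\int_0^8\partial_yH(s+iy)\,dy+Cv(s+8i)^2 .
\end{align*}
Let $s_0$ be the center of $\Delta$. By the Poisson inequality, every nonnegative harmonic function $q$ in the upper half-plane satisfies $\int_\Delta q(s+iy)\,ds\le CLq(s_0+iL)$ for $0<y\le L/2$. Also $|\Phi(s_0+iL)|\le\sigma+CL^{-1}\sup_\R|w|\le C$. Taking $q=\partial_yH$ and $q=v$, and using $\sqrt a\le1+a$, we get \eqref{oneD}.
\end{proof}

\subsection{The local lemma}

\begin{lemma}\label{lem_LLL}
Let $\tau$ be a uniform jitter. Consider countably many closed subsets of $([-\eps/2,\eps/2]^d)^I$, each determined by a finite set of the variables $\tau_j$. Suppose that each has probability at least $1-q$ and shares variables with at most $n$ of the others. If $eq(n+1)\le1$, then their intersection is nonempty.
\end{lemma}

For finitely many sets this is the Lov\'asz local lemma \cite[Chapter 5]{AS}. The general case follows from the compactness of the product space.

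\section{Main technical estimates}\label{sec_main}

\subsection{Sampling on one cube}

\begin{proposition}\label{prop_cube}
Let $D$ be compact with $0<\meas(D)<\cD^-(\Omega)$. There are $\theta,c,C>0$ such that the following holds. Let $\tau$ be a random jitter of spread $\eps$, and let $Q$ be a cube of side $L\ge C\log(1/\eps)$. With probability at least $1-e^{-cL^{d+1}}$, every $g\in L^2(D)$ with
\begin{equation}\label{spread}
\|g\|\le1,\qquad\meas\{\xi\in Q:|\hat g(\xi)|<e^{-\theta L}\}\le\theta L^d
\end{equation}
satisfies $\sum_{j\in J(Q)}|\hat g(X_j)|^2\ge e^{-L}$.
\end{proposition}

\begin{proof}
Fix $\meas(D)<\rho<\rho'<\cD^-(\Omega)$, and then $0<\beta<1/2$ such that
\begin{equation}\label{beta}
(\rho'-3\beta)(1-2\beta)>\rho .
\end{equation}
With $c_0$ from Lemma \ref{lem_dim}, set
\[
\delta=\min(c_0,1/4),\qquad t=e^{-\delta L},\qquad\theta=\min(\beta\delta,\beta/n_\Omega).
\]
By increasing $C$ we may assume that $L$ is large. Then $J=J(Q)$ satisfies $\rho'L^d\le\#J\le CL^d$.

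\textbf{Step 1.} \emph{An upper bound for a determinant.} For $\Sigma\subseteq J$ define an operator on $L^2(D)$ and a function by
\[
S_\Sigma=\mathrm{Id}+t^{-2}\sum_{j\in\Sigma}\langle\,\cdot\,,u_{X_j}\rangle u_{X_j},\qquad G_\Sigma(\xi)=\langle S_\Sigma^{-1}u_\xi,u_\xi\rangle .
\]
The operator $S_\Sigma$ is a finite rank perturbation of the identity. For $j\notin\Sigma$, the formula for a rank one update gives
\begin{equation}\label{update}
\det S_{\Sigma\cup\{j\}}=\big(1+t^{-2}G_\Sigma(X_j)\big)\det S_\Sigma .
\end{equation}
Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $t^2(S_\Sigma-\mathrm{Id})$, and let $E$ be given by Lemma \ref{lem_dim}. Then $\lambda_1\le\#J$. By Ky Fan's maximum principle,
\[
\sum_{k>\dim E}\lambda_k\le\sum_{j\in\Sigma}\dist(u_{X_j},E)^2\le CL^dt^2 .
\]
Therefore
\begin{equation}\label{upper}
\log\det S_\Sigma=\sum_k\log(1+t^{-2}\lambda_k)\le2\delta\rho L^{d+1}+CL^d\log L .
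\end{equation}

\textbf{Step 2.} \emph{Regular indices.} We have $G_\Sigma\in\cB_{2\sigma}$, where $\sigma$ depends only on $D$. On $\R^d$ we have $G_\Sigma\ge(1+t^{-2}\#J)^{-1}\ge e^{-L}$. Call $j\in J$ \emph{regular for $\Sigma$} if $N_{G_\Sigma}(\xi_0)\le N$ for some $\xi_0\in U_j$. By Lemma \ref{lem_DF} and \eqref{count}, at most $CN^{-1/2}L^d$ indices are not regular. We fix the constant $N\ge1$ so that this number is at most $\beta L^d$.

Suppose that $j$ is regular. Then $U_j\subseteq\xi_0+[-2,2]^d$ and $\max_{U_j}G_\Sigma\le e^NG_\Sigma(\xi_0)$. Lemma \ref{lem_cartan} with $r=2$ gives
\begin{equation}\label{small}
\meas\Big\{\xi\in U_j:G_\Sigma(\xi)\le t^{2\beta}\max_{U_j}G_\Sigma\Big\}\le Ct^{\beta/N}.
\end{equation}

\textbf{Step 3.} \emph{Revealing the points.} Fix an ordering of $J$, and let $m=\lceil(\rho'-\beta)L^d\rceil$ and $\Sigma_0=\emptyset$. For $i=1,\dots,m$, let $j_i$ be the first index in $J\setminus\Sigma_{i-1}$ that is regular for $\Sigma_{i-1}$, and put $\Sigma_i=\Sigma_{i-1}\cup\{j_i\}$. Such an index exists because $\#(J\setminus\Sigma_{i-1})>\beta L^d$. Call step $i$ \emph{unlucky} if
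\[
G_{\Sigma_{i-1}}(X_{j_i})\le t^{2\beta}\max_{U_{j_i}}G_{\Sigma_{i-1}} .
\]
Both $j_i$ and $G_{\Sigma_{i-1}}$ are determined by the indices and points revealed in the earlier steps. Conditionally on these, $X_{j_i}$ has its original law. By \eqref{small}, the conditional probability that step $i$ is unlucky is at most $C\eps^{-d}t^{\beta/N}$. This is at most $e^{-cL}$, since $L\ge C\log(1/\eps)$. Hence the probability of at least $\beta L^d$ unlucky steps is at most $2^me^{-c\beta L^{d+1}}\le e^{-c'L^{d+1}}$.

\textbf{Step 4.} \emph{A lower bound for the determinant.} Assume that there are fewer than $\beta L^d$ unlucky steps. Suppose that $g$ satisfies \eqref{spread} and $\sum_{j\in J}|\hat g(X_j)|^2<e^{-L}$. Since $e^{-L}\le\meas(D)t^2$, we have $\langle S_\Sigma g,g\rangle\le2$ for every $\Sigma\subseteq J$. By the Cauchy--Schwarz inequality,
\[
|\hat g(\xi)|^2=\meas(D)\,\big|\langle S_\Sigma^{1/2}g,S_\Sigma^{-1/2}u_\xi\rangle\big|^2\le2\meas(D)\,G_\Sigma(\xi).
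\]
By \eqref{spread} and \eqref{count}, all but at most $\beta L^d$ indices $j\in J$ satisfy $\max_{U_j}|\hat g|\ge e^{-\theta L}\ge t^\beta$. So in at least $(\rho'-3\beta)L^d$ of the steps we have $G_{\Sigma_{i-1}}(X_{j_i})\ge ct^{4\beta}$. In the other steps the factor in \eqref{update} is at least $1$. Thus
\[
\log\det S_{\Sigma_m}\ge(\rho'-3\beta)L^d\big(2(1-2\beta)\delta L-C\big).
\]
By \eqref{beta}, this contradicts \eqref{upper} when $L$ is large.
\end{proof}

\subsection{Linear independence on one cube}

\begin{proposition}\label{prop_indep}
Let $D$ be a finite union of closed dyadic cubes with $\meas(D)>\cD^+(\Omega)$. Let $\tau$ be a uniform jitter of fixed spread $\eps$, and let $\delta>0$. For a cube $Q$ of side $L$, consider the event
\begin{equation}\label{indep}
\Big\|\sum_{j\in J(Q)}c_ju_{X_j}\Big\|\ge e^{-\delta L}\|c\|_\infty\qquad\text{for all }c\in\C^{J(Q)}.
\end{equation}
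Its probability tends to $1$ as $L\to\infty$, uniformly in the position of $Q$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{A periodic model} (cf.\ \cite{Ma}). Write $D=\bigcup_{l=1}^n(v_l+[0,b]^d)$ with distinct $v_l\in b\Z^d$. Distinct characters are linearly independent, so there are $y_1,\dots,y_n\in\R^d$ for which the matrix $(e^{2\pi iy_k\cdot v_l})$ is invertible. For $b\Z^d$-periodic functions $P_k$ it follows that
\[
\int_D\Big|\sum_ke^{2\pi iy_k\cdot x}P_k(x)\Big|^2dx\ge c\sum_k\int_{[0,b]^d}|P_k|^2 .
\]
Hence $\Lambda=\bigcup_k(y_k+b^{-1}\Z^d)$ gives a Riesz sequence in $L^2(D)$. Its density is $nb^d=\meas(D)$.

Adjoin to $\Omega$ an auxiliary lattice, so sparse that the enlarged family still has upper density less than $\meas(D)$. Give the new points independent uniform jitter of spread $\eps$. Tile $\R^d$ by congruent cubes, so large that each contains more points of $\Lambda$ than of the enlarged family. In this way we assign to the points $\omega_j$ of the enlarged family distinct points $\lambda_j\in\Lambda$ with $|\lambda_j-\omega_j|\le C$. Let $J=J(Q)$, and let $J'\supseteq J$ be the corresponding index set for the enlarged family.

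\textbf{Step 2.} \emph{The Gram determinant.} For $s\in\C$, put $X_j^s=\lambda_j+s(X_j-\lambda_j)$ and
\[
\Psi(s)=\det\big(\langle u_{X_j^s},u_{\overline{X_k^s}}\rangle\big)_{j,k\in J'} .
\]
This function is entire. For real $s$ it is the Gram determinant of the vectors $u_{X_j^s}$. By Step 1, $\Psi(0)\ge e^{-CL^d}$. The inequality $|\det(\langle a_j,b_k\rangle)|\le\prod_j\|a_j\|\|b_j\|$ gives $|\Psi(s)|\le e^{CL^d}$ for $|s|\le4$. Define $R$ by
\[
R^{d+1}=L^{d+1/2}.
\]
Apply Lemma \ref{lem_cartan} in one variable, with $N=CL^d$. For every value of the jitter,
\[
\meas\{s\in[0,1]:\Psi(s)\le e^{-R^{d+1}}\}\le CL^de^{-c\sqrt L}.
\]
Let $\gamma=L^{-d-1}$. For $1-\gamma\le s\le1$, the points $X_j^s$ and $X_j$ are uniformly distributed in two cubes whose vertices differ by at most $C\gamma$. So the laws of $(X_j^s)_{j\in J'}$ and $(X_j)_{j\in J'}$ differ in total variation by at most $CL^d\gamma/\eps$. Averaging over these $s$ and using Fubini's theorem, we get
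\begin{equation}\label{gram}
\Prob\big(\Psi(1)\le e^{-R^{d+1}}\big)\le\frac C{\eps L}+CL^{2d+1}e^{-c\sqrt L}\longrightarrow0 .
\end{equation}

\textbf{Step 3.} \emph{Distance to the span.} For $\Sigma\subseteq J$ let
\[
F_\Sigma(\xi)=\dist\big(u_\xi,\mathrm{span}\{u_{X_k}:k\in\Sigma\}\big)^2 .
\]
This equals $\langle\Pi u_\xi,u_\xi\rangle$ for an orthogonal projection $\Pi$, so it belongs to $\cB_{2\sigma}$. Compute $\Psi(1)$ by Gram--Schmidt orthogonalization, taking the indices of $J$ first. This gives
\[
\Psi(1)\le\prod_{k\in J'\setminus J}F_J(X_k),
\]
and all factors are at most $1$. For each $j\in J$ there are at least $cR^d$ indices $k\in J'\setminus J$ with $|X_k-\omega_j|_\infty\le R$. Also $F_{J\setminus\{j\}}\ge F_J$. Hence, outside the event in \eqref{gram}, every $j\in J$ satisfies
\begin{equation}\label{near}
\max_{|\xi-\omega_j|_\infty\le R}F_{J\setminus\{j\}}(\xi)\ge e^{-CR}.
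\end{equation}

Fix $j\in J$ and condition on all the jitter except $\tau_j$. This determines $F_{J\setminus\{j\}}$. If \eqref{near} holds, apply Lemma \ref{lem_cartan} at a point where the maximum is attained, with $r=R+1$ and $N=C'R$. The conditional probability that $F_{J\setminus\{j\}}(X_j)\le e^{-2\delta L}$ is then at most $C\eps^{-d}R^{d+1}e^{-c\delta L/R}$. Since $L/R=L^{1/(2d+2)}$, the sum of these bounds over $j\in J$ tends to $0$.

So, with probability tending to $1$, each $u_{X_j}$ with $j\in J$ has distance at least $e^{-\delta L}$ from the span of the others. This is \eqref{indep}.
\end{proof}

\section{The remaining proofs}\label{sec_final}

\begin{proof}[Proofs of Theorems \ref{th_samp} and \ref{th_rand}]
Fix $\eta$ with $\meas(D_{2\eta})<\cD^-(\Omega)$, and $\sigma$ with $D_{2\eta}\subseteq[-\frac\sigma{2\pi},\frac\sigma{2\pi}]^d$. Let $\theta$ be given by Proposition \ref{prop_cube} for $D_{2\eta}$. Let $i_0$ be given by Lemma \ref{lem_log} for $\sigma$ and $\theta/2$. Let $L\ge C\log(1/\eps)$.

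Call $\nu\in\Z^d$ \emph{good} if the conclusion of Proposition \ref{prop_cube} for $D_{2\eta}$ holds for all the cubes $Q(\nu,2^iL)$, $0\le i\le i_0$. This is a closed condition on $(\tau_j)_{j\in J(Q(\nu,2^{i_0}L))}$, because \eqref{spread} does not involve $\tau$. It fails with probability at most $Ce^{-cL^{d+1}}$.

\textbf{Step 1.} \emph{A pointwise estimate.} Let $0\ne f\in L^2(D)$ and $\xi\in\R^d$. The function $F_1=\hat f\,h(\cdot-\xi)$ attains its maximum modulus $a>0$ at some point $\xi^*$, and $a\ge|\hat f(\xi)|$. Suppose that $\xi^*\in Q(\nu,1)$ with $\nu$ good. The function $F_2=a^{-1}F_1\,h(\cdot-\xi^*)$ belongs to $\cB_\sigma$ and satisfies $|F_2(\xi^*)|=1$. Define $g$ by $\hat g=F_2/\|h\|$. Then $g\in L^2(D_{2\eta})$ and $\|g\|\le1$.

Since $L$ is large, for $\ell\ge L$ the inequality $|\hat g|<e^{-\theta\ell}$ implies $|F_2|<e^{-\theta\ell/2}$. By Lemma \ref{lem_log}, $g$ therefore satisfies \eqref{spread} for one of the cubes $Q(\nu,2^iL)$, $i\le i_0$. Hence $\sum_j|\hat g(X_j)|^2\ge e^{-2^{i_0}L}$. As $|h|\le1$, we conclude that
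\begin{equation}\label{pointwise}
|\hat f(\xi)|^2\le a^2\le e^{CL}\sum_j|\hat f(X_j)|^2\,|h(X_j-\xi)|^2 .
\end{equation}
The integral $\int_Y|h(X_j-\xi)|^2d\xi$ is at most $\|h\|^2$, and it is at most $Ce^{-\sqrt M}$ if $X_j\notin Y+B_M$. By \eqref{bessel}, the integral over $Y$ of the right side of \eqref{pointwise} is therefore at most
\begin{equation}\label{integrated}
e^{CL}\Big(\sum_{X_j\in Y+B_M}|\hat f(X_j)|^2+Ce^{-\sqrt M}\|f\|^2\Big).
\end{equation}

\textbf{Step 2.} \emph{Theorem \ref{th_samp}.} Use the uniform jitter and $L=C\log(1/\eps)$. The event that $\nu$ is good shares variables with at most $CL^d$ of the other such events. If $C$ is large, Lemma \ref{lem_LLL} provides a $\tau$ for which every $\nu$ is good. Then \eqref{pointwise} holds for all $\xi$, and \eqref{integrated} gives \eqref{eq_local}. Taking $Y=\R^d$ and $M\to\infty$ gives the lower bound in \eqref{eq_main}. The upper bound is \eqref{bessel}.

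\textbf{Step 3.} \emph{Theorem \ref{th_rand}.} Take $L=C\log(1/\eps)+C(\log(K/p))^{1/(d+1)}$. With probability at least $1-CK^de^{-cL^{d+1}}\ge1-p$, all $\nu$ with $|\nu|\le2K+\sqrt d$ are good. Assume this, and let $\xi\in Y\subseteq B_K$. If $|\xi^*-\xi|\le K$, then \eqref{pointwise} holds. Otherwise
\[
|\hat f(\xi)|\le|\hat f(\xi^*)|\,|h(\xi^*-\xi)|\le Ce^{-\sqrt K}\|f\| .
\]
Thus $\int_Y|\hat f|^2$ is bounded by \eqref{integrated} plus $CK^de^{-2\sqrt K}\|f\|^2$. Since $M\le K$, this gives \eqref{eq_rand}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_int}]
We may assume that $\eps\le1/2$. Choose a finite union $E$ of closed dyadic cubes, and $\eta>0$, such that $\meas(E)>\cD^+(\Omega)$ and $E_{3\eta}\subseteq D$. Apply Proposition \ref{prop_indep} to $E$, with $\delta=\eta/4$, and to the cubes $Q(\nu,L)$ with $\nu\in\frac L4\Z^d$. The events \eqref{indep} are closed, and each shares variables with at most $9^d$ others. For large $L$, Lemma \ref{lem_LLL} gives an $\eps$-perturbation for which all of them hold.

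For a finitely supported sequence $c$, write $P_c(x)=\sum_jc_je^{2\pi iX_j\cdot x}$. Choose $k$ with $|c_k|=\|c\|_\infty$, and then $\nu\in\frac L4\Z^d$ with $|\omega_k-\nu|_\infty\le L/8$. Put $c_j'=c_jH_L(X_j-X_k)$, so that $c'_k=c_k$. Let $\mu$ be the probability density with $\hat\mu=H_L$. Then
\[
P_{c'}(x)=\int\mu(y)e^{2\pi iX_k\cdot y}P_c(x-y)\,dy,\qquad\text{so}\qquad\|P_{c'}\|_{L^2(E)}\le\|P_c\|_{L^2(E_{2\eta})} .
\]
For $j\notin J(Q(\nu,L))$ we have $|X_j-X_k|_\infty\ge L/4$. By \eqref{window}, the sum of $|c_j'|$ over these $j$ is at most $Ce^{-\eta L/2}\|c\|_\infty$. Applying \eqref{indep} to the remaining terms, we find
\[
\|P_c\|_{L^2(E_{2\eta})}\ge\meas(E)^{1/2}\big(e^{-\eta L/4}-Ce^{-\eta L/2}\big)\|c\|_\infty=:a\|c\|_\infty ,
\]
and $a>0$ if $L$ is large.

By the Hahn--Banach theorem, there are $g_j\in L^2(E_{2\eta})$ with $\|g_j\|\le1/a$ and $\hat g_j(X_l)=\delta_{jl}$. Given $c$, define $f\in L^2(D)$ by
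\[
\hat f(\xi)=\sum_jc_j\,\hat g_j(\xi)\,h(\xi-X_j).
\]
Then $\hat f(X_j)=c_j$ and $|\hat f|\le Ca^{-1}\sum_j|c_j||h(\cdot-X_j)|$. The function $h$ is integrable and $\sum_j|h(\cdot-X_j)|$ is bounded, so $\|f\|\le Ca^{-1}\|c\|_2$. Finally,
\[
\|c\|_2^2=\sum_j\overline{c_j}\,\hat f(X_j)=\int_Df\,\overline{P_c}\le Ca^{-1}\|c\|_2\,\|P_c\|_{L^2(D)} .
\]
This is the lower Riesz bound. The upper bound is dual to \eqref{bessel}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro_generic}]
For bounded $\tau$, the family $\Omega_\tau$ is relatively separated and has the same densities as $\Omega$. Let $E$ be a finite union of closed dyadic cubes. If $\meas(E)<\cD^-(\Omega)$, consider the set of $\tau$ for which $\Omega_\tau$ gives a frame for $L^2(E)$. It is open by \eqref{stab} and dense by Theorem \ref{th_samp}, both applied to $\Omega_\tau$. If $\meas(E)>\cD^+(\Omega)$, consider the set of $\tau$ for which $\Omega_\tau$ gives a Riesz sequence in $L^2(E)$. It is open by the dual form of \eqref{stab}, and dense by Theorem \ref{th_int} applied to the interior of $E$.

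There are countably many such $E$. By Baire's theorem, the intersection of these sets is a dense $G_\delta$. Every $D$ as in (a) is contained in some $E$ of the first kind, and every $D$ as in (b) contains some $E$ of the second kind. This gives the lower bounds, and the upper bounds follow from \eqref{bessel}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro_rate}]
By \eqref{eq_local} and \eqref{bessel}, for every subspace $\cR$, every $K$ and every $M\ge1$,
\begin{align*}
\eps^CV(\cR,K)&\le V(\cR,\Omega_\tau,K+M)+Ce^{-\sqrt M},\\
V(\cR,\Omega_\tau,K)&\le CV(\cR,K+M)+C/M .
\end{align*}
Part (a) follows by taking $M$ large. For (b), the Borel--Cantelli lemma shows that almost surely \eqref{eq_rand} holds, with $p=K^{-2}$, for all large integers $K$. Take $K=\lceil K_N\rceil$, $Y=B_{K_N}$ and $M=\sqrt{K_N}$, and note that $e^{-\sqrt M}=o(A_K)$.
\end{proof}

\end{document}
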